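\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\al}{\alpha}\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Deift's problem for the Toda lattice]{Hidden singularity and Deift's problem\\ for the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
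\begin{abstract}
We prove that the Toda lattice has solutions with real analytic quasiperiodic
initial data that are not almost periodic in time. Thus the discrete version of
Deift's conjecture is false. The examples exist for every irrational frequency,
and are explicit up to one parameter, which has to avoid a countable set. Almost
periodicity fails at every lattice site and for every phase. The initial Lax
operator has a hidden singularity in the sense of \cite{BJK1,BJK2}, which gives it
zero-measure spectrum. We show that the time frequencies of its gaps are
rationally independent. An almost periodic orbit would then have a singular Jacobi
operator in its closure, and this is impossible.
\end{abstract}
\maketitle

\section{Introduction}

The Toda lattice describes a chain of particles with exponential interaction
between neighbors. In Flaschka's variables $a_n>0$, $b_n\in\R$, $n\in\Z$, its
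equations of motion are
\begin{equation}\label{toda}
 \dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2).
\end{equation}
They are equivalent to the Lax equation $\dot J=[B,J]$ on $\ell^2(\Z)$, where
\begin{equation}\label{lax}
 (J\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1},\qquad
 (B\psi)_n=a_n\psi_{n+1}-a_{n-1}\psi_{n-1}.
\end{equation}
Bounded initial data give a unique global bounded solution, and the Jacobi
operators $J(t)$ are all unitarily equivalent \cite[Chapter~12]{Te}. We call a
Jacobi operator \emph{singular} if one of its hopping coefficients $a_n$ vanishes,
and a quasiperiodic family singular if it contains such an operator.

If the initial data are periodic in $n$, the flow is a linear motion on a torus,
and the solution is almost periodic in $t$. Deift \cite{De1,De2} conjectured, for
the KdV equation, that almost periodicity in time persists for all almost periodic
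initial data. The same question for \eqref{toda} is known as the discrete version
of Deift's conjecture \cite{LYZZ}.

There are many positive results. For KdV they include small analytic
quasiperiodic data with Diophantine frequency \cite{DG,BDGL}. For the Toda lattice,
almost periodicity in time was obtained by Vinnikov and Yuditskii \cite{ViY} and by
Binder, Damanik, Luki\'c, and VandenBoom \cite{BDLV} for classes of reflectionless
data. Leguil, You, Zhao, and Zhou \cite{LYZZ} obtained it for subcritical analytic
one-frequency potentials, under an arithmetic condition on the frequency. In all
these results the spectrum is absolutely continuous.

In the opposite direction, Damanik, Luki\'c, Volberg, and Yuditskii \cite{DLVY}
proposed a program for a KdV counterexample, based on \cite{VY}. Chapouto, Killip,
and Vi\c san \cite{CKV} disproved the conjecture for KdV, with a solution that
loses continuity, and hence almost periodicity, in the \emph{space} variable. This
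cannot happen on the lattice, where \eqref{toda} is an ordinary differential
equation in $\ell^\infty$ that preserves spatial almost periodicity. We are not
aware of an earlier counterexample for the Toda lattice, or of one with analytic
quasiperiodic data for either equation.

Our starting point comes from a different problem. Becker, Jitomirskaya, and
Krasovsky \cite{BJK1,BJK2} found that critical Harper-type operators, even those
with hopping bounded away from zero, are isospectral to singular Jacobi families.
They used this hidden singularity to bound the dimension of the spectrum. Since the
Toda flow moves an operator within its isospectral set, one may ask whether the flow
can find such a singularity. We show that, for suitable data, an almost periodic flow
would have to find it, while almost periodicity also keeps each $a_n(t)$ away from zero.

\subsection{Failure of almost periodicity}

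Almost periodicity is always understood in the sense of Bohr. We write
$e(x)=e^{2\pi ix}$ and $\T=\R/\Z$. For $\kappa>1$, $\theta\in\T$, and $m\in\R$,
consider the initial data
\begin{equation}\label{data}
 a_{2k}(0)=\bigl|1+\kappa\, e(\theta+k\al)\bigr|,\qquad
 a_{2k+1}(0)=1,\qquad b_n(0)=(-1)^nm .
\end{equation}
These sequences are obtained by sampling real analytic functions along the
rotation $(x,j)\mapsto(x+\al/2,j+1)$ of $\T\times\Z/2\Z$, and the $a_n(0)$ are
bounded away from zero. The operator $J(0)$ is a fiber of the magnetic Hamiltonian
of a honeycomb lattice with bond strengths $1,1,\kappa$ and staggered mass $m$.

\begin{theorem}\label{main}
Let $\al$ be irrational and $\kappa>1$. There is a countable set
$\mathcal N\subset\R$ such that, for every $m\notin\mathcal N$, every
$\theta\in\T$, and every $n\in\Z$, the function
\[
 t\mapsto\bigl(a_n(t),b_n(t)\bigr)
\]
determined by \eqref{toda} and \eqref{data} is not almost periodic. In particular,
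$t\mapsto J(t)$ is not almost periodic in the operator norm or in the strong
operator topology.
\end{theorem}

No condition is imposed on $\al$, which may be, for example, the golden mean. So
the failure is not caused by Liouville approximation or by a lack of smoothness.

\subsection{A spectral criterion}

Only three properties of \eqref{data} enter the dynamical part of the proof. Let
$0<\inf c_n\le\sup c_n<\infty$, and let $J_m$ be the Jacobi operator with
\begin{equation}\label{general}
 a_n=c_n,\qquad b_n=(-1)^nm .
\end{equation}
The operator $J_0^2$ preserves the sequences supported on even sites. Denote its
restriction to them by $H$, regard $H$ as a Jacobi operator in the variables
$\phi_k=\psi_{2k}$, and set $\Sigma=\spec(H)$. We assume the following.
\begin{itemize}
\item[(A1)] $J_0$ is invertible, and $\Sigma$ has zero Lebesgue measure.
\item[(A2)] $\Sigma$ is the support of a probability measure $\rho$ of finite
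logarithmic energy.
\item[(A3)] For each $\ep>0$ there is a neighborhood of $\Sigma$ in $\C$ such that,
for $E$ in it, every solution of $H\phi=E\phi$ is $O(e^{\ep|k|})$.
\end{itemize}

\begin{theorem}\label{criterion}
Assume \textup{(A1)--(A3)}. There is a countable set $\mathcal N\subset\R$,
depending only on $\Sigma$, such that, for $m\notin\mathcal N$, the solution of
\eqref{toda} with $J(0)=J_m$ has no site $n$ at which $(a_n(t),b_n(t))$ is almost
periodic.
\end{theorem}

The critical almost Mathieu operator provides further examples. For $w\ge6$, the
equation $y(x)=w+2\cos2\pi x-1/y(x-\al)$ has a real analytic solution $y\ge3$, by
the contraction principle in a thin strip. Take $c_{2k}^2=y(\theta+k\al)$ and
$c_{2k+1}=1/c_{2k}$. Then $J_0$ is invertible and $H-w$ is the critical almost
Mathieu operator. Its spectrum has measure zero (see \cite{BJK1}) and its Lyapunov
exponent vanishes there \cite{BJ}, so (A1)--(A3) follow as in
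Section~\ref{sec:data}.

We do not determine the set $\mathcal N$. Our argument also says nothing about KdV,
or about data with $a_n(0)\equiv1$, because the alternating parameter $m$ is
essential to it.

In Section~\ref{sec:data} we pass from \eqref{data} to a singular family and verify
(A1)--(A3). In Section~\ref{sec:freq} we assume that the solution is almost
periodic, and study the rotation in time of the Weyl solution at energies in the
gaps. The rotation numbers are masses of a measure that is determined by the
spectrum. The integral equation for this measure has a kernel whose derivative in
$m^2$ is of rank one, which allows us to prove rational independence. In
Section~\ref{sec:limit} we cut one bond, and use the independence to find a limit
of the orbit for which the cut produces no spectral shift on a whole interval. Such
an operator must be singular.

Some of the ingredients have well-known precedents. Rational independence of gap
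frequencies is used to rule out almost periodicity in \cite{VY,DLVY}, there for
spectra of positive measure. The function $W$ of Section~\ref{sec:freq} is a time
analogue of the Floquet exponent of Johnson and Moser \cite{JM}. Relations between
a single hopping coefficient, a Krein function, and the measure of the spectrum go
back to \cite{DS,PR}.

\section{Spectrum of the initial data}\label{sec:data}

Throughout this section $\al$ is irrational and $\kappa>1$. Our goal is the
following.

\begin{theorem}\label{thm:data}
The sequence $c_n=a_n(0)$ of \eqref{data} satisfies \textup{(A1)--(A3)} for every
$\theta$, and $\Sigma$ does not depend on $\theta$.
\end{theorem}

Put $h(x)=|1+\kappa e(x)|$, $h_k=h(\theta+k\al)$, and $(T\phi)_k=\phi_{k+1}$. With
respect to the even and odd sites,
\begin{equation}\label{block}
 J_0=\begin{pmatrix}0&L^*\\ L&0\end{pmatrix},\qquad L=T+h,\qquad
 (H_\theta\phi)_k=h_k\phi_{k+1}+(1+h_k^2)\phi_k+h_{k-1}\phi_{k-1},
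\end{equation}
where $H_\theta=L^*L$. By minimality of the rotation, $\Sigma=\spec(H_\theta)$ is
independent of $\theta$. It is the support of the density of states measure $\rho$,
which is defined by
$\int f\,d\rho=\int_\T\langle\delta_0,f(H_\theta)\delta_0\rangle\,d\theta$.
Since $\int_\T\ln h=\ln\kappa$, the Thouless formula for the Lyapunov exponent of
$H_\theta$ reads
\begin{equation}\label{thouless}
 \gamma(E)=\int\ln|E-E'|\,d\rho(E')-\ln\kappa,\qquad E\in\C .
\end{equation}

\subsection{Reduction to a singular Jacobi family}

As for the boundary $\mathcal L_{\mathrm I}$ in \cite{BJK2}, the singularity is
revealed by Aubry duality.

\begin{lemma}\label{lem:dual}
The Jacobi family $\wh H_\theta$ with coefficients
\[
 \wh a_k=2\kappa\,\bigl|\cos\pi(\theta+(k+1)\al)\bigr|,\qquad
 \wh b_k=\kappa^2+4\cos^2\pi(\theta+k\al)
\]
has density of states $\rho$ and Lyapunov exponent $\gamma$.
\end{lemma}

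\begin{proof}
On $L^2(\T;\ell^2(\Z))$, let $S$ be multiplication by $e(\theta+k\al)$. A diagonal
unitary can replace the hopping coefficients by their moduli, and does not change
the density of states. Hence $\rho$ is the spectral measure of
$(1+T+\kappa S)^*(1+T+\kappa S)$ for the vector $1\otimes\delta_0$. The duality
transform
\[
 (\mathcal U\varphi)(\theta,k)=\sum_{j\in\Z}e\bigl(-j(\theta+k\al)\bigr)
 \int_\T e(-kx)\varphi(x,j)\,dx
\]
is unitary, fixes this vector, and satisfies $\mathcal US=T^{-1}\mathcal U$ and
$\mathcal UT=S\mathcal U$; see \cite[Section~3]{BJK1}. It therefore carries our
operator to
\[
 (1+S+\kappa T^{-1})^*(1+S+\kappa T^{-1})
 =\kappa^2+|1+S|^2+\kappa T(1+S)+\kappa(1+S^*)T^{-1}.
\]
Taking moduli of the hopping coefficients gives $\wh H_\theta$. The mean of
$\ln\wh a_0$ is again $\ln\kappa$, so the Thouless formula for $\wh H_\theta$ has
the same right-hand side as \eqref{thouless}.
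\end{proof}

\subsection{Vanishing of the Lyapunov exponent}

We use two facts from Avila's global theory \cite{Av}. Let $A:\T\to SL(2,\R)$ be
analytic, and let $\Lambda_A(y)$ be the Lyapunov exponent of the cocycle
$(\al,A(\cdot+iy))$, an even convex function of $y$. Then the right derivative
$\Lambda_A'(0+)$ belongs to $2\pi\Z$. If this derivative is zero and
$\Lambda_A(0)>0$, the cocycle is uniformly hyperbolic.

\begin{lemma}\label{lem:zero}
We have $\gamma(E)=0$ for all $E\in\Sigma$.
\end{lemma}

\begin{proof}
The vectors $(h_{k-1}\phi_k,\phi_{k-1})^T$ built from a solution of
$H_\theta\phi=E\phi$ are propagated by the matrices $A(\theta+k\al)$, where
\[
 A(x)=\frac{C(x)}{h(x-\al)},\qquad
 C(x)=\begin{pmatrix}E-1-h(x)^2&-h(x-\al)^2\\1&0\end{pmatrix}.
\]
Here $\det A=1$, and $C$ is entire because $h(x)^2=1+\kappa^2+2\kappa\cos2\pi x$.
For small $|y|$, the function $h(x+iy)$ has no zeros, and the mean of
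$\ln|h(x+iy)|$ is $\ln\kappa$ by Jensen's formula. Thus
$\Lambda_C(y)=\Lambda_A(y)+\ln\kappa$ for small $|y|$.

The function $\Lambda_C$ is convex on $\R$. As $y\to+\infty$, the matrix
$e(x+iy)C(x+iy)$ tends, uniformly in $x$, to a constant upper triangular matrix with
diagonal $(-\kappa,0)$. By subadditivity,
\begin{equation}\label{infty}
 \limsup_{y\to+\infty}\bigl(\Lambda_C(y)-2\pi y\bigr)\le\ln\kappa .
\end{equation}
Suppose that $E\in\Sigma$ and $\gamma(E)=\Lambda_A(0)>0$. The cocycle is not
uniformly hyperbolic, since otherwise $H_\theta-E$ would have a bounded inverse. So
$\Lambda_C'(0+)\ge2\pi$, and convexity gives
$\Lambda_C(y)\ge\gamma(E)+\ln\kappa+2\pi y$ for all $y>0$. This contradicts
\eqref{infty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
By unique ergodicity, $\|(h^{-1}T)^n\|^{1/n}\to1/\kappa<1$. So $L=h(1+h^{-1}T)$ is
invertible, and so is $J_0$.

We now argue as in \cite[Section~4]{BJK1}. The coefficients $\wh a_k$ come
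arbitrarily close to zero in both directions, so $\wh H_\theta$ has no absolutely
continuous spectrum \cite{Do}. By Kotani theory, in the form valid for
log-integrable hopping \cite[Theorem~8]{BHJ}, the almost sure absolutely continuous
spectrum is the essential closure of $\{E\in\R:\gamma(E)=0\}$. This set therefore
has measure zero. It contains $\Sigma$ by Lemma~\ref{lem:zero}, and (A1) follows.

Lemma~\ref{lem:zero} and \eqref{thouless} give
$\iint\ln|E-E'|\,d\rho\,d\rho=\ln\kappa$, which is (A2). Finally, $\gamma$ is upper
semicontinuous on $\C$, so $\gamma<\ep$ in a neighborhood of $\Sigma$. Over a
uniquely ergodic base, the Lyapunov exponent of a continuous cocycle bounds the
exponential growth rate along every orbit \cite{Fu}. This gives (A3).
\end{proof}

\section{Time frequencies of the gaps}\label{sec:freq}

From now on we assume (A1)--(A3). Let $(\Gamma\psi)_n=(-1)^n\psi_n$. Then
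$J_m=J_0+m\Gamma$ and $\Gamma J_0=-J_0\Gamma$, so that $J_m^2=J_0^2+m^2$. The
unitary operator $\sgn J_0$ commutes with $J_0$ and exchanges the even and odd
sites. Hence $\spec(J_0^2)=\Sigma\subset(0,\infty)$. Moreover, $(\sgn J_0)\Gamma$
anticommutes with $J_m$. It follows that
\begin{equation}\label{K}
 K:=\spec(J_m)=\{x\in\R:\ x^2-m^2\in\Sigma\}.
\end{equation}
By (A1) and (A2), $K$ has measure zero and no isolated points, and it does not
contain $0$ or $\pm m$. Put $K_+=K\cap(0,\infty)$ and $R=\max K$. By a \emph{gap} we
mean a bounded component of $\R\setminus K_+$.

Let $J(t)$ be the Toda solution with $J(0)=J_m$. Its \emph{hull} $\X$ is the closure
of $\{J(t):t\in\R\}$ under pointwise convergence of the coefficients. This is a
compact metrizable space, on which the topology is that of strong operator
convergence. The hypothesis that we will eventually refute is
\begin{itemize}
\item[(AP)] for some $n$, the function $t\mapsto(a_n(t),b_n(t))$ is almost periodic.
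\end{itemize}

In this section we prove that, under (AP), the orbit realizes any finite set of
boundary conditions in the gaps.

\begin{theorem}\label{thm:hit}
There is a countable set $\mathcal N\subset\R$, depending only on $\Sigma$, with the
following property. Suppose that $m\notin\mathcal N$, that \textup{(AP)} holds, and
that $x_1,\dots,x_N$ lie in distinct gaps. Then there is $J\in\X$ such that, for
each $j$, the solution of $J\psi=x_j\psi$ that is square summable at $+\infty$
satisfies $\psi_0+\psi_1=0$.
\end{theorem}

\subsection{The hull of an almost periodic solution}

\begin{lemma}\label{lem:hull}
Assume \textup{(AP)}. Then $t\mapsto\Phi(J(t))$ is almost periodic for every
continuous $\Phi:\X\to\C$. Every $J\in\X$ is nonsingular and has spectrum $K$.
\end{lemma}

\begin{proof}
All coefficients are bounded by $R$, so by \eqref{toda} their time derivatives of
each order are bounded, uniformly in $n$. A uniformly continuous derivative of an
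almost periodic function is almost periodic. Thus, if a coefficient is almost
periodic, so is its derivative.

Next, if $a_n$ is almost periodic, then $\inf_ta_n(t)>0$. Indeed,
$a_n(t)\ge a_n(0)/2$ on a relatively dense set of times, and $|\dot a_n|\le2Ra_n$.
Using the identities
\[
 b_{n+1}-b_n=\dot a_n/a_n,\qquad a_n^2-a_{n-1}^2=\dot b_n/2,
\]
we can now pass from one site to the next in either direction. We find that all
coefficients are almost periodic and that $\inf_ta_n(t)>0$ for every $n$. So the
elements of $\X$ are nonsingular. The first claim follows from the
Stone--Weierstrass theorem.

Let $J_*=\lim J(t_k)$. A strong limit cannot have new spectrum, so
$\spec(J_*)\subset K$. By Bochner's criterion we may pass to a subsequence along
which every coefficient of $J(t_k+s)$ converges uniformly in $s\in\R$. The limit
$J_*(s)$ is a bounded solution of \eqref{toda} with $J_*(0)=J_*$, so its spectrum
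does not depend on $s$. The uniform convergence gives $J_*(-t_k)\to J(0)$ strongly.
Hence $K\subset\spec(J_*)$.
\end{proof}

\subsection{Rotation of the Weyl solution}\label{sec:rotation}

Assume (AP). For $J\in\X$ and $z\in\C\setminus K$, the equation $J\psi=z\psi$ has
nonzero solutions $\psi$ and $\psi^-$ that are square summable at $+\infty$ and
$-\infty$, respectively. Each is unique up to a factor \cite[Chapter~2]{Te}.

The point $[\psi_0:\psi_1]\in\mathbb{CP}^1$ is continuous in $(J,z)$ and holomorphic
in $z$. To see this, recall that for $j\le0\le n$ the Green function
$\langle\delta_n,(J-z)^{-1}\delta_j\rangle$ equals $\psi_n\psi^-_j$ divided by the
Wronskian. One of $\psi^-_{-1}$, $\psi^-_0$ is nonzero, and the resolvent is
strongly continuous on $\X\times(\C\setminus K)$.

Set
\[
 \chi=\psi_0+i\psi_1 .
\]
For real $x\notin K$ the solution can be taken real. Then
\begin{equation}\label{zeta}
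 \zeta_x(J)=\chi/\overline\chi
\end{equation}
is a continuous unimodular function on $\X$, and $\zeta_x(J)=-i$ exactly when
$\psi_0+\psi_1=0$.

By Bohr's theorem on mean motion (see \cite{JT}), a unimodular almost periodic
function has the form $\exp i(\omega t+g(t))$, with $\omega\in\R$ and $g$ real and
almost periodic. The number $\omega$ is its \emph{mean motion}. We now compute it
for \eqref{zeta}.

\begin{proposition}\label{prop:motion}
Assume \textup{(AP)}. There is a finite positive measure $\nu$ on $K_+$ such that
\begin{equation}\label{inteq}
 \int\ln\frac{x+y}{|x-y|}\,d\nu(y)=x\qquad\text{for all }x\in K_+ .
\end{equation}
For $x$ in a gap, the mean motion of $t\mapsto\zeta_x(J(t))$ is
$-2\pi\nu\bigl((x,\infty)\bigr)$.
\end{proposition}

\begin{proof}
\emph{Step 1: evolution of the Weyl solution.} For $\ep>0$, let $\ell^2_\ep$ be the
Hilbert space with norm $\|\psi\|_\ep^2=\sum_ne^{2\ep\min(n,0)}|\psi_n|^2$. In this
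space $B(t)$ is bounded, and its self-adjoint part has norm at most $2R\sinh\ep$.
Solutions of $\dot\psi=B(t)\psi$ therefore satisfy
\begin{equation}\label{growth}
 \|\psi(t)\|_\ep\le e^{2R|t|\sinh\ep}\,\|\psi(0)\|_\ep,\qquad t\in\R .
\end{equation}
Let $z\notin K$, and let $\psi(0)$ be the solution of $J(0)\psi=z\psi$ that is
square summable at $+\infty$. Since $\inf c_n>0$, it belongs to $\ell^2_\ep$ for
some $\ep$. By the Lax equation, $(J(t)-z)\psi(t)$ solves the same linear equation
as $\psi(t)$, so it vanishes for all $t$. Thus $\psi(t)$ is the corresponding
solution for $J(t)$. Eliminating $\psi_{-1}$ and $\psi_2$, we obtain
\begin{equation}\label{two}
 \dot\psi_0=(b_0-z)\psi_0+2a_0\psi_1,\qquad
 \dot\psi_1=(z-b_1)\psi_1-2a_0\psi_0 .
\end{equation}

\emph{Step 2: the Floquet exponent.} For $\Im z>0$ we have
$\psi_1/\psi_0=-a_0m_+(z)$, where $m_+$ is the Weyl function of the restriction of
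$J$ to $n\ge1$. This ratio lies in the lower half-plane, so $\chi\ne0$. For real
$z\notin K$ we also have $\chi\ne0$. By compactness of $\X$, there is an open set
$\mathcal D\subset\C\setminus K$, containing $\{\Im z\ge0\}\setminus K$, on which
$\chi\ne0$ for all $J\in\X$. For each $z\in\mathcal D$, $|\chi|$ is comparable to
$|\psi_0|+|\psi_1|$, uniformly on $\X$.

By \eqref{two}, $\dot\chi/\chi=\Phi(J(t),z)$, where $\Phi$ is continuous on
$\X\times\mathcal D$ and holomorphic in $z$. By Lemma~\ref{lem:hull}, the mean value
\[
 W(z)=-\lim_{t\to\pm\infty}\frac1t\int_0^t\Phi(J(s),z)\,ds
\]
exists and is the same for both signs. It is holomorphic on $\mathcal D$ by Vitali's
theorem. The function
\begin{equation}\label{u}
 u(z)=-\lim_{t\to\pm\infty}\frac1t\ln\bigl(|\psi_0(t)|+|\psi_1(t)|\bigr)
\end{equation}
equals $\Re W$ on $\mathcal D$ and satisfies $u(\bar z)=u(z)$. So it is defined and
harmonic on all of $\C\setminus K$. For real $x\notin K$, the mean motion of
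$\zeta_x(J(t))$ is $-2\Im W(x)$.

As $z\to\infty$, we have $\psi_1/\psi_0=a_0/z+O(|z|^{-2})$, uniformly on $\X$.
Substitution into \eqref{two} gives $\Phi=b_0-z+O(|z|^{-1})$. Hence
\begin{equation}\label{asym}
 W(z)=z-\overline b+O(|z|^{-1}),
\end{equation}
where $\overline b\in\R$ is the mean value of $b_0(t)$.

\emph{Step 3: boundary values.} Fix $\ep>0$ and let $z$ be close to $K$. The even
entries $\phi_k=\psi_{2k}(0)$ solve $H\phi=(z^2-m^2)\phi$, so they are
$O(e^{\ep|k|})$ by (A3). The odd entries at $t=0$ are given by
\[
 (z+m)\psi_{2k+1}=c_{2k}\psi_{2k}+c_{2k+1}\psi_{2k+2},
\]
and $z\ne-m$. Thus $\psi(0)\in\ell^2_\ep$. Applying \eqref{growth} with both signs of
$t$ in \eqref{u}, we get $|u(z)|\le2R\sinh\ep$. Therefore $u$ extends to a continuous
function on $\C$ that vanishes on $K$. By \eqref{asym}, $u(z)-\Re z$ is bounded.

\emph{Step 4: the measure $\nu$.} The set $K$ is symmetric. So $u(z)+u(-\bar z)$ is
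bounded, harmonic off $K$, and zero on $K$, and it must vanish identically. In
particular, $u=0$ on the imaginary axis. In the right half-plane $u$ is bounded
below, so $u\ge0$ there by the Phragm\'en--Lindel\"of principle. Being nonnegative,
zero on $K_+$, and harmonic elsewhere, $u$ is subharmonic in this half-plane.

Thus $\Re z-u(z)$ is a bounded superharmonic function in the right half-plane that
vanishes on the imaginary axis. By the Riesz decomposition theorem, it is the Green
potential of a finite positive measure $\nu$ on $K_+$:
\begin{equation}\label{riesz}
 u(z)=\Re z-\int\ln\Bigl|\frac{z+y}{z-y}\Bigr|\,d\nu(y),\qquad\Re z>0 .
\end{equation}
For $z\in K_+$ this is \eqref{inteq}. In the first quadrant, \eqref{riesz}
determines $W$ up to an imaginary constant, and \eqref{asym} fixes the constant:
\[
 W(z)=z-\int\ln\frac{z+y}{z-y}\,d\nu(y),
\]
with the principal branch of the logarithm. Letting $z$ tend to a point $x$ of a gap,
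we obtain $\Im W(x)=\pi\nu((x,\infty))$.
\end{proof}

\subsection{Rational independence}

The next statement concerns only the set $\Sigma$, and makes no use of the flow.

\begin{proposition}\label{prop:indep}
There is a countable set $\mathcal N\subset\R$ such that the following holds for
$m\notin\mathcal N$. If a finite positive measure $\nu$ on $K_+$ satisfies
\eqref{inteq}, and $x_1,\dots,x_N$ lie in distinct gaps, then the numbers
$\nu((x_j,\infty))$ are rationally independent.
\end{proposition}

\begin{proof}
We move to the fixed set $\Sigma$ by the substitution $E=x^2-\mu$, where $\mu=m^2$.
For $\mu\ge0$ and $E,E'>0$, put
\[
 s_\mu(E)=\sqrt{E+\mu},\qquad r_\mu=\frac1{s_\mu},\qquad
 g_\mu(E,E')=\ln\frac{\bigl(s_\mu(E)+s_\mu(E')\bigr)^2}{|E-E'|}.
\]
The image of $\nu$, which we still call $\nu$, satisfies
\begin{equation}\label{inteq2}
 \int g_\mu(E,E')\,d\nu(E')=s_\mu(E),\qquad E\in\Sigma .
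\end{equation}
The proof rests on the identities
\begin{equation}\label{rankone}
 \partial_\mu g_\mu(E,E')=r_\mu(E)\,r_\mu(E'),\qquad
 \partial_\mu s_\mu=\tfrac12r_\mu .
\end{equation}

\emph{Step 1: the energy space.} The kernel $g_0$ is the Green function of
$\Omega=\C\setminus(-\infty,0]$, restricted to the positive axis. Green energy is a
positive definite form on signed measures of finite energy \cite[Section~II.5]{ST}.
Let $\mathcal M$ be the real vector space of finite signed measures $\sigma$ on
$\Sigma$ with $\iint g_0\,d|\sigma|\,d|\sigma|<\infty$. Let $\mathcal H$ be its
completion for the inner product $(\sigma,\sigma')=\iint g_0\,d\sigma\,d\sigma'$.

Fix a compact interval $\Delta\subset(0,\infty)$ with $\Sigma$ in its interior. A
real function $\varphi\in C_c^\infty(\Omega)$ is the Green potential of a signed
measure of energy $\|\nabla\varphi\|_2^2/2\pi$. By the Cauchy--Schwarz inequality,
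$|\int\varphi\,d\sigma|\le\|\nabla\varphi\|_2\|\sigma\|$. We apply this to
$f(\Re E)$ times a fixed cutoff function, first for smooth $f$. By density and the
Riesz representation theorem, we obtain a bounded linear map $f\mapsto\wh f$ from
$C^1(\Delta)$ to $\mathcal H$ such that
\[
 (\sigma,\wh f\,)=\int f\,d\sigma,\qquad\sigma\in\mathcal M .
\]
The vector $\wh f$ depends only on $f|_\Sigma$. It is nonzero unless $f|_\Sigma=0$,
since $f\,d\rho\in\mathcal M$ by (A2), and $\rho$ has support $\Sigma$.

By \eqref{rankone}, the form $\iint g_\mu\,d\sigma\,d\sigma'$ is represented by the
bounded self-adjoint operator
\[
 G_\mu=I+\int_0^\mu(\,\cdot\,,\wh r_y)\,\wh r_y\,dy\ \ge\ I .
\]
The functions $\wh r_\mu$, $\wh s_\mu$, $G_\mu$, and $G_\mu^{-1}$ are real analytic
in $\mu\in[0,\infty)$. Define $\nu_\mu=G_\mu^{-1}\wh s_\mu\in\mathcal H$. A positive
measure $\nu$ that satisfies \eqref{inteq2} has finite energy, so it coincides with
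$\nu_\mu$.

\emph{Step 2: no linear relation holds for all $\mu$.} Let $f\in C^1(\Delta)$ with
$f|_\Sigma\ne0$. We claim that the analytic function $F_f(\mu)=(\nu_\mu,\wh f\,)$ is
not constant. Put
\[
 \sigma_\mu=G_\mu^{-1}\wh f,\qquad
 p(\mu)=\tfrac12-(\nu_\mu,\wh r_\mu),\qquad q(\mu)=(\sigma_\mu,\wh r_\mu).
\]
Differentiating with the help of \eqref{rankone}, we find
\begin{equation}\label{ode}
 \partial_\mu\nu_\mu=p(\mu)\,G_\mu^{-1}\wh r_\mu,\qquad
 \partial_\mu\sigma_\mu=-q(\mu)\,G_\mu^{-1}\wh r_\mu,\qquad
 F_f'(\mu)=p(\mu)\,q(\mu).
\end{equation}
If $F_f$ is constant, then by analyticity either $p\equiv0$ or $q\equiv0$.

Suppose that $p\equiv0$. Then $\nu_\mu=\nu_0$ by \eqref{ode}, and so
$(\nu_0,\wh r_\mu)=\frac12$ for all $\mu$. This is impossible, because $r_\mu\to0$
in $C^1(\Delta)$ as $\mu\to\infty$.

Suppose that $q\equiv0$. Then $\sigma_\mu=\sigma_0=\wh f$, and so
$(\wh f,\wh r_\mu)=0$ for all $\mu$. For large $\mu$,
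\[
 r_\mu(E)=\sum_{k\ge0}\binom{-1/2}{k}\mu^{-k-1/2}E^k
\]
converges in $C^1(\Delta)$, and none of the binomial coefficients vanishes. Hence
$(\wh f,\wh P)=0$ for every polynomial $P$. Polynomials are dense in $C^1(\Delta)$,
so $(\wh f,\wh f\,)=0$. This contradicts $f|_\Sigma\ne0$ and proves the claim. In
particular, $F_f$ has at most countably many zeros.

\emph{Step 3: the exceptional set.} Consider the functions on $\Sigma$ of the form
\begin{equation}\label{step}
 f=\sum_{j=1}^Nn_j\mathbf 1_{(E_j,\infty)},
\end{equation}
where $N\ge1$, the $n_j$ are nonzero integers, and $E_1<\dots<E_N$ lie in distinct
bounded components of $\R\setminus\Sigma$. There are countably many of them, and each
extends to an element of $C^1(\Delta)$. Each is nonzero on $\Sigma$, since it equals
$n_1$ at the right endpoint of the component containing $E_1$.

Let $\mathcal N$ be the set of $m$ such that $F_f(m^2)=0$ for some $f$ of the form
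\eqref{step}. By Step~2 it is countable. A nontrivial integer relation among the
numbers $\nu((x_j,\infty))$ says that $F_f(m^2)=0$ for such an $f$, so it can occur
only when $m\in\mathcal N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hit}}

We need a version of Kronecker's theorem that allows almost periodic corrections to
the phases.

\begin{lemma}\label{lem:kron}
Let $\zeta_1(t),\dots,\zeta_N(t)$ be unimodular almost periodic functions with
rationally independent mean motions. Then $(\zeta_1(t),\dots,\zeta_N(t))$, $t\in\R$,
is dense in the $N$-dimensional torus.
\end{lemma}

\begin{proof}
Write $\zeta_j(t)=\exp i(\omega_jt+g_j(t))$. By uniform approximation, it suffices to
treat the case where the $g_j$ are real trigonometric polynomials. Their frequencies,
together with the $\omega_j$, generate a free abelian subgroup of $\R$. Let
$\lambda=(\lambda_1,\dots,\lambda_d)$ be a basis of it. Then $\omega=M\lambda$ and
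$g(t)=P(\lambda t)$, where $M$ is an integer $N\times d$ matrix, and
$P:\R^d\to\R^N$ is continuous and $2\pi$-periodic in each variable.

The independence of the $\omega_j$ implies that $M$ has rank $N$, and so it has a
real right inverse $Q$. Given $\tau\in\R^N$, the bounded continuous map
$x\mapsto\tau-P(Qx)$ has a fixed point $x$ by Brouwer's theorem. Then $y=Qx$
satisfies $My+P(y)=\tau$. By Kronecker's theorem, $\lambda t_k\to y$ modulo
$2\pi\Z^d$ for some sequence $t_k$. Along it, $\zeta_j(t_k)\to e^{i\tau_j}$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
Take $\mathcal N$ from Proposition~\ref{prop:indep}. By
Propositions~\ref{prop:motion} and~\ref{prop:indep}, the functions
$\zeta_{x_j}(J(t))$ have rationally independent mean motions. Lemma~\ref{lem:kron}
gives times $t_k$ such that $\zeta_{x_j}(J(t_k))\to-i$ for all $j$. Any limit point
$J\in\X$ of $J(t_k)$ has the required property.
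\end{proof}

\section{A singular operator in the hull}\label{sec:limit}

\subsection{Cutting a bond}

Let $J$ be a bounded Jacobi operator with all $a_n\ge0$, and let
$v=\delta_0+\delta_1$. The rank one perturbation
\[
 J^{\rm cut}=J-a_0\langle v,\cdot\,\rangle v=J^-\oplus J^+
\]
removes the bond between the sites $0$ and $1$. Here $J^-$ and $J^+$ act on $n\le0$
and $n\ge1$, and their diagonal entries at the cut are $b_0-a_0$ and $b_1-a_0$. The
perturbation determinant is
\[
 D_J(z)=1-a_0\langle v,(J-z)^{-1}v\rangle .
\]
If $a_0>0$, it is strictly decreasing on each interval of $\R\setminus\spec(J)$. If
$a_0=0$, it is identically $1$. For zero-measure spectrum, positivity of $D_J$ on an
interval is enough to detect a singularity.

\begin{lemma}\label{lem:cut}
Let $I$ be an open interval that meets the essential spectrum of $J$, and suppose that
$\spec(J)\cap I$ has measure zero. If $D_J\ge0$ on $I\setminus\spec(J)$, then $J$ is
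singular.
\end{lemma}

\begin{proof}
Suppose that all $a_n>0$. Then $\Im D_J(z)<0$ for $\Im z>0$, and
$D_J(z)=1+2a_0/z+O(|z|^{-2})$ at infinity. The exponential Herglotz representation
gives
\[
 D_J(z)=\exp\Bigl(-\int_\R\frac{\xi(x)}{x-z}\,dx\Bigr),\qquad
 \xi(x)=-\frac1\pi\arg D_J(x+i0)\in[0,1],\qquad\int\xi=2a_0 .
\]
On the open set $I\setminus\spec(J)$, the function $D_J$ is nonnegative and locally
strictly decreasing, hence positive. This set has full measure in $I$, so $\xi=0$
almost everywhere on $I$. Therefore $D_J$ extends analytically across $I$ and is
positive there. By the resolvent identity,
\[
 \langle v,(J^{\rm cut}-z)^{-1}v\rangle=\frac1{a_0}\Bigl(\frac1{D_J(z)}-1\Bigr).
\]
The right-hand side is analytic and real on $I$, so the spectral measure of
$J^{\rm cut}$ for $v$ gives no mass to $I$.

This measure is the sum of the spectral measures of $J^-$ for $\delta_0$ and of $J^+$
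for $\delta_1$. Both vectors are cyclic, because no $a_n$ vanishes. Thus
$J^{\rm cut}$ has no spectrum in $I$. By Weyl's theorem, $J$ has no essential
spectrum in $I$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{criterion}}

Take $\mathcal N$ from Theorem~\ref{thm:hit}, let $m\notin\mathcal N$, and suppose
that (AP) holds. Let $I=(\min K_+,\max K_+)$. The set $I\setminus K$ is the union of
the gaps, which we enumerate as $(l_j,r_j)$, $j\ge1$.

For $j\le N$, choose $x_{j,N}\in(l_j,r_j)$ with $r_j-x_{j,N}<1/N$. Let
$J^{(N)}\in\X$ be the operator given by Theorem~\ref{thm:hit} for these $N$ points.
Fix $j$, write $x=x_{j,N}$, and let $\psi$ be the solution of $J^{(N)}\psi=x\psi$
that is square summable at $+\infty$. Since $\psi_0=-\psi_1$, the vector
$\phi=\psi\mathbf 1_{n\ge1}$ is an eigenvector of the cut operator, with eigenvalue
$x$. As $x\notin K$, this means that
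\[
 \phi=a_0\langle v,\phi\rangle\,(J^{(N)}-x)^{-1}v,\qquad\langle v,\phi\rangle\ne0,
\]
where $a_0$ is the coefficient of $J^{(N)}$. Pairing with $v$ gives
$D_{J^{(N)}}(x)=0$. By monotonicity,
\[
 D_{J^{(N)}}>0\quad\text{on }(l_j,x_{j,N}),\qquad 1\le j\le N .
\]

Let $J_*\in\X$ be a limit point of the sequence $J^{(N)}$. For $x\notin K$, the number
$D_J(x)$ depends continuously on $J\in\X$. Hence $D_{J_*}\ge0$ on every gap. By
Lemma~\ref{lem:hull}, $\spec(J_*)=K$. This set has measure zero and no isolated
points, so it is the essential spectrum of $J_*$, and it meets $I$.
Lemma~\ref{lem:cut} now shows that $J_*$ is singular. But by Lemma~\ref{lem:hull},
the hull contains no singular operator. Therefore (AP) is false, which proves
Theorem~\ref{criterion}.

Theorem~\ref{main} follows from Theorems~\ref{criterion} and~\ref{thm:data}. The
exceptional set is the same for all $\theta$, because it depends only on
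$\Sigma$.\qed

\end{document}
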